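\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{predl}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\Si}{\Sigma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\cM}{{\cal M}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
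\newcommand{\cO}{{\cal O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RG}{R\Gamma}
\newcommand{\pf}{\noindent{\sl Proof.} }
\newcommand{\sub}[1]{\bigskip\noindent{\bf #1}\\}

\begin{document}

\begin{center}
{\Large\bf Separation of variables in quantum Hitchin systems\\[1mm]
of arbitrary rank and genus}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We separate the variables in the quantum Hitchin system of rank $N$ on a curve of genus $g\ge2$, for all $N$ and $g$. The separation is a composition of $N-1$ Fourier transforms. It identifies the quantum Hitchin Hamiltonians, including the highest ones, with ratios of determinants built from ordinary differential operators, as conjectured by Enriquez and Rubtsov. It is also a unitary operator from the space of $N^2(g-1)+1$ fermions on the curve onto the space of square integrable half-densities on the moduli space of stable bundles of degree $N(g-1)+1$. The Slater determinants attached to opers with real monodromy go to an orthogonal basis of eigenfunctions. This gives an integral formula for these eigenfunctions and a determinant formula for their norms.
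\end{abstract}

\section{Introduction}

A point of the Hitchin system \cite{H} on a compact Riemann surface $\Si$ of genus $g\ge2$ is a vector bundle $F$ of rank $N\ge2$ with a Lax operator $L\in H^0(\End F\otimes K)$, where $K$ is the canonical bundle. The integrals of motion are the coefficients of the spectral curve
\begin{equation}\label{spec}
\det(p-L(z))=0 .
\end{equation}
Levin and Olshanetsky \cite{LO} related the integrals of degree higher than two to the ${\cal W}$-structures of $\Si$, which are given by differential operators of higher order. They obtained non-autonomous flows that turn into the Hitchin flows at the critical level, and they raised the problem of the corresponding quantum equations. At the critical level the quantum integrals exist by the work of Beilinson and Drinfeld \cite{BD}. Here we construct an explicit unitary transformation that reduces their spectral problem to one ordinary differential equation of order $N$ on $\Si$.

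Fix a square root of $K$ and put
$$
\ga=g-1,\qquad a=\frac{N-1}2,\qquad d=N^2\ga+1 .
$$
Let $\cM$ be the moduli space of stable bundles of rank $N$ and degree $N\ga+1$. It is a smooth projective variety of dimension $d$. Let $\cM^\circ\subset\cM$ be the dense open set where $H^0(F)$ is spanned by one section $s$. The classical separated variables are
\begin{equation}\label{sov}
\{z_1,\dots,z_d\}=\{s\wedge Ls\wedge\dots\wedge L^{N-1}s=0\},\qquad
p_i=L\big|_{F_{z_i}/\langle s,Ls,\dots,L^{N-1}s\rangle}.
\end{equation}
They define a birational symplectomorphism between $T^*\cM$ and the symmetric power $S^dT^*\Si$ \cite{Sk,Hu,GNR}; see \cite{DDX} for related correspondences. Each pair $(z_i,p_i)$ satisfies the same equation (\ref{spec}).

The quantum counterpart of (\ref{spec}) is an {\em oper}, that is, a holomorphic differential operator $K^{-a}\to K^{a+1}$ of order $N$ with leading coefficient $1$. Opers form an affine space of dimension $d$:
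$$
D(E)=P_0+E_1P_1+\dots+E_dP_d,\qquad E\in\C^d .
$$
Here $P_0$ is a fixed oper and $P_1,\dots,P_d$ is a basis of the operators of order less than $N$, compatible with the filtration by order. Let $P_j(z_i)$ act in the $i$-th variable on $\Si^d$. Put
$$
\De_0=\det\big(P_j(z_i)\big)_{i,j=1}^d ,
$$
and let $-\De_j$ be the same determinant with the column $P_j$ replaced by $P_0$. The ratios $\De_0^{-1}\De_j$ commute \cite{ER1,BT}. Enriquez and Rubtsov \cite{ER2} conjectured that the map (\ref{sov}) can be quantized so as to identify these ratios with the quantum Hitchin Hamiltonians. They checked this in rank two on a rational curve with marked points, where it is Sklyanin's separation for the Gaudin model \cite{Sk}. The elliptic case in rank two is treated in \cite{EFR}.

There is also a Hilbert space problem. Teschner \cite{T} used the separation in rank two to argue that single-valued eigenfunctions correspond to opers with real monodromy. Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2} conjectured that such eigenfunctions form a basis of the square integrable half-densities. Ambrosino and Teschner \cite{AT} proved this in rank two and genus zero by means of a unitary separation of variables. We construct the separation, both algebraic and unitary, in every rank and every genus $g\ge2$.

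\begin{theor}\label{th1}
There are a square root $K_\cM^{1/2}$ of the canonical bundle of $\cM$ and an isomorphism $\iota$ from the skew field of fractions of the differential operators on $S^d\Si$ onto that on $\cM$, which preserves orders and induces (\ref{sov}) on symbols. The elements
$$
H_j=\iota(\De_0^{-1}\De_j),\qquad j=1,\dots,d,
$$
are commuting holomorphic differential operators on $K_\cM^{1/2}$ over the whole of $\cM$. Their symbols are the Hitchin integrals.
\end{theor}

Put $H_0=1$. Let $\cH$ be the Hilbert space of square integrable sections of $K^{a+1}\otimes\bar K^{-a}$ on $\Si$, and let $L^2(\cM)$ be that of half-densities on $\cM$. Neither depends on a metric. We write $|K|^{-2a}=K^{-a}\otimes\bar K^{-a}$.

\begin{theor}\label{th2}
The composition (\ref{U}) of $N-1$ Fourier transforms is a unitary operator
$$
\cU:\La^d\cH\longrightarrow L^2(\cM).
$$
For every smooth section $u$ of $|K|^{-2a}$, every $Y\in\La^{d-1}\cH$ and every smooth symmetric section $\Phi$ of $(|K|^{-2a})^{\boxtimes d}$ we have, in the sense of distributions on $\cM^\circ$,
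\begin{equation}\label{sep}
\sum_{j=0}^dH_j\,\cU(P_ju\wedge Y)=0,\qquad\qquad H_j\,\cU\De_0\Phi=\cU\De_j\Phi .
\end{equation}
\end{theor}

The first equation says that $\sum_jP_j^*(z_i)\,\cU^{-1}H_j^*\vf=0$ for each $i$ and each test half-density $\vf$ on $\cM^\circ$. This is the quantum form of (\ref{spec}) in the variable $z_i$.

Let $\cR\subset\C^d$ be the set of $E$ for which the monodromy representation of $D(E)$ is isomorphic to its complex conjugate. For $E\in\cR$ the equation $D(E)\tau=0$ has a nonzero single-valued solution $\tau_E$ in $|K|^{-2a}$, unique up to a factor (Proposition \ref{real}).

\begin{theor}\label{th3}
The half-densities
\begin{equation}\label{eig}
f_E=\cU\De_0\prod_{i=1}^d\tau_E(z_i)=\cU\det\big(P_j\tau_E(z_i)\big)_{i,j=1}^d,\qquad E\in\cR,
\end{equation}
form an orthogonal basis of $L^2(\cM)$. They satisfy $H_jf_E=E_jf_E$ on $\cM^\circ$, and
\begin{equation}\label{norm}
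\|f_E\|^2=\det\Big(\int_\Si P_j\tau_E\,\overline{P_k\tau_E}\Big)_{j,k=1}^d .
\end{equation}
The operators $H_j$ on $C_c^\infty(\cM^\circ)$ extend to commuting normal operators with simple joint spectrum $\cR$.
\end{theor}

The chain of Fourier transforms is the one used by Drinfeld \cite{Dr} and Laumon \cite{La} to construct automorphic sheaves; see \cite{FGV}. In rank two its relation to the separation of variables was observed by Frenkel \cite{Fr}. We apply it to differential operators and to twisted half-densities, which makes unitarity immediate. The main difficulty is that consecutive transforms are linked only by birational maps, so the differential equations could acquire boundary terms. We exclude them by working on moduli stacks, where half-densities are treated as in \cite{BK}. We use neither the Beilinson--Drinfeld Hamiltonians nor the geometric Langlands correspondence.

Section 2 deals with the separated equations. In Section 3 we define $\cU$, and in Section 4 we prove Theorem \ref{th1}. Section 5 treats the boundary terms and proves Theorems \ref{th2} and \ref{th3}. The conclusion lists what is not covered.

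\section{The separated equations}

\noindent{\bf 1. Determinants.}\\
Let $P_j$ have order $N-k_j$. The leading coefficients of the $P_j$ with $k_j=k$ form a basis of $H^0(K^k)$, so $1+\ga k^2$ of the indices $j\geq1$ have $k_j\le k$. The symbols of $P_0,\dots,P_d$ are linearly independent functions on $T^*\Si$. Hence the $\De_j$ are nonzero and
\begin{equation}\label{ord}
\ord\De_0=\sum_{k=1}^{N-1}(1+\ga k^2),\qquad \ord\De_j=\ord\De_0+k_j .
\end{equation}
The cofactor $M_{ij}$ of $P_j(z_i)$ in $\De_0$ commutes with all operators in $z_i$, and
\begin{equation}\label{cof}
\sum_iM_{ij}P_k(z_i)=\de_{jk}\De_0\quad(k\ge1),\qquad \sum_iM_{ij}P_0(z_i)=-\De_j .
\end{equation}
So the matrix $(M_{ij})$ and its transpose are invertible over the skew field of fractions. Multiplying by them, one checks that
\begin{equation}\label{cram}
\sum_{j=0}^dP_j(z_i)\,\De_0^{-1}\De_j=0,\qquad \sum_{j=0}^d\De_j\De_0^{-1}\,P_j(z_i)=0 .
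\end{equation}
For $i\ne l$ the first identity gives $\sum_{j,k\ge1}P_j(z_i)P_k(z_l)[\De_0^{-1}\De_j,\De_0^{-1}\De_k]=0$. By the Laplace expansion all these commutators vanish. This is the commutativity theorem of \cite{ER1,BT}.

\sub{2. Opers with real monodromy.}
Let $\cS$ be the Sobolev space of sections of $|K|^{-2a}$ with $N$ derivatives in $L^2$, for the hyperbolic metric. The operator $D(E):\cS\to\cH$ is elliptic. By the Riemann--Roch theorem its index is $-\sum_{k=0}^{N-1}(2k+1)\ga=1-d$.

The transpose $P^t$ of a holomorphic operator $P:K^{-a}\to K^{a+1}$ acts between the same bundles. Put $P^\dagger=\overline{P^t}$. Holomorphic and antiholomorphic operators commute, so two integrations by parts give
\begin{equation}\label{normal}
(Pu,Qv)=(Q^\dagger u,P^\dagger v),\qquad u,v\in\cS .
\end{equation}
For smooth $u$ let $W_r(u)=\det(\p^i\bp^ju)_{i,j=0}^{r-1}$ and $W_0=1$. This is a section of $|K|^{r(r-N)}$; in particular $W_N(u)$ is a function. We measure sections of powers of $|K|$ by the metric $|dz|/(1-|z|^2)$ on the universal cover.

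\begin{lem}\label{schwarz}
$\max|u|^N\le\max|W_N(u)|$.
\end{lem}
\pf The $W_r$ satisfy the Toda equations $W_r\p\bp W_r-\p W_r\,\bp W_r=W_{r-1}W_{r+1}$, by Jacobi's identity for determinants (cf.\ \cite{LS}). We argue as in the Ahlfors--Schwarz lemma. Let $m_r$ be the maximum of the norm of $W_r$, where $0<r<N$, and suppose that $m_r>0$. At a point of maximum the Laplacian of the logarithm of this norm is not positive. This gives $r(N-r)m_r^2\le m_{r-1}m_{r+1}$. So if $m_1>0$, then all $m_r$ are positive and $m_{r+1}/m_r\ge m_r/m_{r-1}\ge m_1$. $\Box$

\medskip
Put $R=2+|E|$. We call a quantity {\em moderate} if it is at most $R^C$ with $C$ independent of $E$. The value of $C$ may change from line to line.

\begin{predl}\label{real}
(a) $D(E)$ has a kernel in $\cS$ if and only if $E\in\cR$. The kernel is then spanned by one section $\tau_E$, and $P_1\tau_E,\dots,P_d\tau_E$ is a basis of the orthogonal complement $\cQ_E$ of the range. The vectors $\Psi_E=P_1\tau_E\wedge\dots\wedge P_d\tau_E$ are pairwise orthogonal.

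(b) $\|D(E)u\|\ge R^{-C}\min(1,{\rm dist}(E,\cR))\,\|u\|_\cS$.

(c) Let $E^0\in\cR$, normalize $\tau_{E^0}$ in $L^2$, and let $\cS'\subset\cS$ be its $L^2$-orthogonal complement. For $|E-E^0|<R^{-C}$ we have $\cH=D(E)\cS'\oplus\cQ_{E^0}$, and there is a holomorphic $u(E)\in\tau_{E^0}+\cS'$ such that $b(E)=D(E)u(E)$ lies in $\cQ_{E^0}$. The map $b$ is biholomorphic onto its image. The projections, $u(E)$, and the inverses of $D(E)|_{\cS'}$ and of $db$ are moderate.
\end{predl}

In particular $\cR$ is discrete. For ${\rm SL}_N$-opers discreteness is due to Faltings \cite{Fa} when $N=2$ and to Dimakis and Wentworth \cite{DW} in general. We need the polynomial bounds.

\medskip
\pf Write $D=D(E)=\p^N+q\p^{N-1}+\cdots$, so that $\pm D^\dagger=\bp^N-\bar q\,\bp^{N-1}+\cdots$. Let $u$, of unit $L^2$-norm, be a combination of eigenfunctions of $D^*D$ with eigenvalues at most $\ve^2\le1$. By elliptic estimates each $C^m$-norm of $u$ is moderate. By (\ref{normal}), $\|D^\dagger u\|=\|Du\|\le\ve$. By interpolation each $C^m$-norm of $Du$ and $D^\dagger u$ is at most $\ve^{1/2}R^C$. Differentiating $W=W_N(u)$, we get the same bound for
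$$
\p W+qW,\qquad \bp W-\bar qW,\qquad\mbox{and hence for}\quad d|W|^2 .
$$
By Lemma \ref{schwarz} there is $C_0$ such that for $\ve\le R^{-C_0}$ the function $|W|$ is bounded below on $\Si$ by a positive constant. This has two consequences.

First, $D^*D$ has at most one eigenvalue below $R^{-2C_0}$, counted with multiplicity. Indeed, the homogeneous polynomial $u\mapsto W_N(u)(z_0)$ has a nontrivial zero on every two-dimensional space.

Second, the matrix $(\p^i\bp^ju)$ has a moderate inverse. So the coefficients of an operator $P$ of order less than $N$ are bounded by $R^C\|Pu\|_{C^{N-1}}$. Interpolating once more, we get
\begin{equation}\label{gram}
\Big\|\sum_{j\ge1}c_jP_ju\Big\|\ge R^{-C}|c| .
\end{equation}

Now suppose that at a point $E^0$ the lowest eigenvalue is $\ve^2$, where $\ve\le R^{-C_1}$ and $C_1$ is large. Let $u$ be its unit eigenfunction and $\cS'$ the $L^2$-orthogonal complement of $u$. Then $D=D(E^0)$ has a moderate inverse on $D\cS'$, and the orthogonal complement $\cQ$ of $D\cS'$ has dimension $d$. For $|E-E^0|<R^{-C}$ the Neumann series gives $\cH=D(E)\cS'\oplus\cQ$, and a unique $u(E)\in u+\cS'$ with $b(E)=D(E)u(E)\in\cQ$. We have $|b(E^0)|=\ve$, and $\p_jb(E^0)$ is the orthogonal projection of $P_ju$ to $\cQ$. This projection changes $P_ju$ by at most $\ve R^C$, because
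$$
|(P_ju,Dv)|=|(D^\dagger u,P_j^\dagger v)|\le\ve R^C\|Dv\|,\qquad v\in\cS' .
$$
By (\ref{gram}), $db(E^0)$ has a moderate inverse. The constants so far do not depend on $C_1$. By the inverse function theorem and the Cauchy estimates, $b$ is biholomorphic on a ball of radius $R^{-C}$, and for large $C_1$ it has a zero within distance $\ve R^C$ of $E^0$. At that zero $D(E)$ has a kernel. This proves (b), (c) and the second sentence of (a), with $\cR$ replaced by the set where $D(E)$ has a kernel.

Let $\mathbb V$ be the local system of solutions of $D(E)$. That of $D(E)^t$ is $\mathbb V^*$. By (\ref{normal}) an element $\tau$ of the kernel is also killed by $D(E)^\dagger$. So the kernel is the space of flat sections of $\mathbb V\otimes\overline{\mathbb V}{}^*$. A nonzero $\tau$ is a nondegenerate tensor, since $W_N(\tau)\ne0$. Thus there is a kernel exactly when $E\in\cR$.

Finally let $E\ne E'$ lie in $\cR$. The nonzero vector $(D(E')-D(E))\tau_E=D(E')\tau_E$ lies in $\cQ_E$ and is orthogonal to $\cQ_{E'}$. Hence $(\Psi_E,\Psi_{E'})=0$. $\Box$

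\sub{3. A division theorem.}
Consider the complex of Eagon--Northcott type with terms $\cC_k=S^k\cS\otimes\La^{d-k}\cH$, $0\le k\le d$ (Hilbert tensor products), and differential
$$
\de_E(u_1\cdots u_k\otimes Y)=\sum_iu_1\cdots\widehat{u_i}\cdots u_k\otimes\big(D(E)u_i\wedge Y\big).
$$

\begin{predl}\label{div}
If $\Psi\in\La^d\cH$ is orthogonal to all $\Psi_E$, $E\in\cR$, then $\Psi=\de_EY(E)$ identically in $E$, for some polynomial $Y:\C^d\to\cC_1$.
\end{predl}
\pf In the ball of Proposition \ref{real}(c) the splitting of $\cH$ gives $\Psi=\de_EY'(E)+c(E)$, where $Y'$ and $c(E)\in\La^d\cQ_{E^0}$ are holomorphic and moderate. At $E^0$ the splitting is orthogonal, so $c(E^0)=0$. The components of $b$ are coordinates vanishing at $E^0$. Therefore, on a smaller ball of radius $R^{-C}$, we have $c(E)=b(E)\wedge c'(E)=\de_E(u(E)\otimes c'(E))$ with $c'$ holomorphic and moderate. So $\de_EY=\Psi$ has a holomorphic moderate solution in such a ball around each point of $\cR$. We take these balls disjoint.

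Outside $\cR$ let $\Gamma=(D^*D)^{-1}D^*$. Let $\kappa:\cC_k\to\cC_{k+1}$ be the odd derivation that takes $v\in\cH$ to $\Gamma v\in\cS$. On $\cC_k$ the operator $\de\kappa+\kappa\de$ equals $k$ plus the number of exterior factors that lie in the range of $D$. The range has codimension $d-1$, so this operator is at least $1$, also for $k=0$. Hence $\kappa'=\kappa(\de\kappa+\kappa\de)^{-1}$ is a contracting homotopy. By Proposition \ref{real}(b) it is moderate, together with each derivative in $E$, outside the balls of half the radius.

Glue $\kappa'\Psi$ to the local solutions by cut-off functions with moderate derivatives. We get a smooth $Y_1$ with $\de Y_1=\Psi$, holomorphic in the smaller balls. Put $Y_{k+1}=\kappa'\bp Y_k$, where $\bp$ is taken in $E$. Then $Y_k$ is a moderate $(0,k-1)$-form with values in $\cC_k$, and
$$
\de Y_{k+1}=\bp Y_k,\qquad \bp Y_d=0 .
$$
By H\"ormander's theorem \cite[Theorem 4.4.2]{Ho}, a $\bp$-closed form of positive degree on $\C^d$ that is square integrable with weight $(1+|E|^2)^{-m}$ has a primitive that is square integrable with weight $(1+|E|^2)^{-m-2}$. The estimate is uniform, so it applies componentwise to forms with values in a Hilbert space. Solve $\bp Z_d=Y_d$, and then $\bp Z_k=Y_k-\de Z_{k+1}$ for $k=d-1,\dots,2$. The function $Y=Y_1-\de Z_2$ is entire and square integrable with a polynomial weight. So it is a polynomial, and $\de Y=\Psi$. $\Box$

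\section{The chain of Fourier transforms}

\noindent{\bf 1. Sheaves with a section.}\\
For $1\le k\le N-1$ let $\Coh_k$ be the stack of coherent sheaves $F$ on $\Si$ of rank $k$, possibly with torsion, such that
$$
H^1(F)=0,\qquad \chi(F)=1+\ga(N-k)^2 .
$$
It is smooth, irreducible and of finite type. It is a quotient $[B/G]$, where $B$ is an open part of a Quot scheme and $G$ is a general linear group. It carries two vector bundles, dual to each other by Serre duality,
$$
V_k=\Hom(K^{k-N},F),\qquad V_k^\vee=\Ext^1(F,K^{k+1-N}),\qquad\mbox{of rank}\quad r_k=d-\ga k^2\ge4 .
$$
The same letters denote their total spaces. They are quotients $[U/G]$, and we call $U$ a {\em chart}. Their {\em generic parts}, where $F$ is a stable bundle and the vector is nonzero, are varieties of dimension $d$ fibred in projective spaces.

Let $X_k\subset V_k$ be the open substack where $s:K^{k-N}\to F$ is injective. A pair $(F,s)\in X_k$ is the same as the sheaf $F/s$ together with an extension class $e$. This applies also to a bundle in $\cM^\circ$ with its section. We get open embeddings
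\begin{equation}\label{chain}
S^d\Si\subset X_1\subset V_1,\qquad V_1^\vee\supset X_2\subset V_2,\qquad\dots,\qquad V_{N-1}^\vee\supset\cM^\circ .
\end{equation}
The first is the locus where $F$ is a line bundle.

The complement of $\cM^\circ$ in $\cM$ has codimension at least two. Indeed, consider a stratum of constant $h^0(F)\ge2$ and choose $0\ne\phi\in\Hom(F,K)$. At a smooth point of the stratum the covectors $\sigma\otimes\phi$, $\sigma\in H^0(F)$, are conormal to it.

\sub{2. Line bundles.}
For $F$ of rank $k\le N$ put $\cL=\det F\otimes K^{(N-1)+\dots+(N-k)}$. This line bundle has degree $d$ and does not change under $F\mapsto F/s$. Define
\begin{equation}\label{mu}
\mu_k=\det\RG(\cL\otimes K^a)\otimes\det\RG(\cL)^{-2}\otimes\bigotimes_{j=1}^{k-1}\det\RG(F\otimes K^{N-j}).
\end{equation}
Let $\mu$ denote $\mu_k$ on $V_k$, $\mu_k\otimes\det V_k$ on $V_k^\vee$, and $\mu_N$ on $\cM^\circ$. These bundles agree on the overlaps in (\ref{chain}), once we trivialize the constant lines $\det\RG(K^j)$. On each stack let $\la$ be the product of $\mu^{-1}$ with the canonical bundle. The passage from $V_k$ to $V_k^\vee$ multiplies the canonical bundle by $(\det V_k)^2$, so it multiplies both $\la$ and $\mu$ by $\det V_k$.

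On $S^d\Si$ the canonical bundle is $\det\RG(\cL)^{-1}$, and $\det\RG(\cL\otimes K^a)\otimes\det\RG(\cL)^{-1}$ is the descent of $(K^a)^{\boxtimes d}$. So sections of $\la$ are symmetric sections of $(K^{-a})^{\boxtimes d}$, and sections of $\mu$ are antisymmetric sections of $(K^{a+1})^{\boxtimes d}$. Thus the $\De_j$ are holomorphic differential operators $\la\to\mu$ on $S^d\Si$.

\begin{lem}\label{wt}
Let $F=F_0\oplus T\in\Coh_k$, where $F_0$ is locally free and $T$ is a torsion sheaf of length $\ell\ge0$. Put $c=r_k+(k-1)\ell$. Then $c>k\ell$, and the group $\C^*$ that scales $F_0$ acts with weight $-c+\ga k(N-k)$ on $\mu_k$ and with weight $-c-k\ell$ on the canonical bundle of $V_k$.
\end{lem}
\pf We have $c-k\ell=\chi(F_0\otimes K^{N-k})>\chi(F_0)\ge0$. The weight on $\cL$ is $k$, so the first two factors in (\ref{mu}) contribute $k(N\ga-d)$. The others contribute $\sum_j\chi(F_0\otimes K^{N-j})=(k-1)(d-\ell)$. The canonical bundle is $\det R\Hom(F,F)\otimes(\det V_k)^{-1}$, and its weight is $-2k\ell-(r_k-\ell)$. $\Box$

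\sub{3. The unitary operator.}
The modulus of a section of $\mu\otimes\bar\la$ is a half-density. So the square integrable sections of $\mu\otimes\bar\la$ on the generic part form a Hilbert space, which does not change under the embeddings (\ref{chain}). For $V_1$ it is $\La^d\cH$.

By Lemma \ref{wt} with $\ell=0$, such a section restricts on a fibre of $V_k$ to a function $f$ that is homogeneous of degree $-r_k$ under positive dilations. Put
$$
({\cal F}_kf)(e)=\pi^{-r_k}\int f(s)\exp\big(\langle e,s\rangle-\overline{\langle e,s\rangle}\big)\,d^{2r_k}s ,
$$
in the sense of tempered distributions. The degree is minus half the real dimension. So by Bochner's formula \cite[Ch.~IV, Theorem 4.1]{SW} each spherical harmonic is multiplied by a number of modulus one. Hence ${\cal F}_k$ is a unitary operator from the Hilbert space of $V_k$ onto that of $V_k^\vee$. We define
\begin{equation}\label{U}
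\cU={\cal F}_{N-1}\circ\dots\circ{\cal F}_1 .
\end{equation}
In Section 4 we identify both $\la$ and $\mu$ on $\cM^\circ$ with $K_\cM^{1/2}$. The target of $\cU$ is then $L^2(\cM)$.

\sub{4. The first stack.}
A point of $X_1$ is a torsion sheaf $F/s$ of length $d$ with a class $e\in\Ext^1(F/s,K^{1-N})\simeq\C^d$. A local coordinate near the support acts on this space by a matrix $A$. So $X_1$ is locally the stack of pairs $(A,e)$ modulo ${\rm GL}_d$, which is studied in \cite{GG}. The eigenvalues $z_i$ of $A$ form the divisor of $\det s$, and $\mu$ is pulled back from $S^d\Si$ by this divisor. Put
$$
J=\prod_{i<j}(z_i-z_j),\qquad t=\det(e,Ae,\dots,A^{d-1}e).
$$
The sheaf $F$ is locally free exactly when $t\ne0$. In that case $(A,e)$ is obtained from a companion matrix and the first basis vector by a matrix of determinant $t$. It follows that the quotient of $dA\,de$ by the invariant form on ${\rm GL}_d$ is $\pm tJ\,dz_1\cdots dz_d$. Therefore, in local frames on the chart,
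\begin{equation}\label{frames}
\mbox{a section $\Psi(z)$ of $\mu$ becomes }\Psi/J,\qquad\mbox{a section $\Phi(z)$ of $\la$ becomes }\Phi/t .
\end{equation}
Let $\tilde U$ be the variety of points of the chart $U$ with a complete $A$-invariant flag. It is smooth and maps to $\Si^d$. The Grothendieck--Springer map $\tilde U\to U$ is proper, of degree $d!$, with Jacobian $J$. In a basis adapted to the flag a generic $A$ is diagonalized by a unitriangular matrix, so
\begin{equation}\label{tri}
t=\pm J\prod_{i=1}^d\Big(e_i+\sum_{j>i}c_{ij}(A)\,e_j\Big).
\end{equation}

\section{The quantum Hamiltonians}

\noindent{\bf 1. Fourier transform of operators.}\\
Over the locus of simple bundles, $V_k$ minus the zero section is a fibration in projective spaces. A holomorphic differential operator between two line bundles on it is represented, locally on the base, by an operator of the same order that is polynomial and homogeneous in $s$ and $\p_s$. The representative is unique modulo the left ideal generated by the Euler equation. The substitution
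$$
s\mapsto\p_e,\qquad \p_s\mapsto-e
$$
gives an operator on $V_k^\vee$ between the same bundles multiplied by $\det V_k$. This correspondence is bijective and respects composition. It raises the order by the degree of homogeneity. On principal symbols it is the partial Legendre transformation $T^*V_k\simeq T^*V_k^\vee$.

A rational operator $\la\to\la$ is a fraction of two polynomial operators of degree zero. To see this, clear the denominator and then multiply by an operator with constant coefficients along the fibres. So the chain (\ref{chain}) gives an isomorphism $\iota$ of skew fields that preserves orders. It extends to operators $\la\to\mu$. By Lemma \ref{wt} such an operator has degree
\begin{equation}\label{deg}
-r_k+2\ga k(N-k)=-\big(1+\ga(N-k)^2\big)
\end{equation}
on $V_k$.

\sub{2. Regularity.}
\vspace{-6mm}
\begin{predl}\label{reg}
At each step the transforms of $\De_0,\dots,\De_d$ are differential operators without poles along any divisor of $V_k^\vee$. In particular $\iota(\De_j)$ is a holomorphic differential operator on $\cM^\circ$.
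\end{predl}
\pf Let $k\ge2$ and assume the statement for $V_{k-1}^\vee$. The complement of $X_k$ in $V_k$ has codimension at least $r_k$ (see Section 5.1). So the operators are holomorphic on $V_k$ over the simple bundles, and so are their transforms on $V_k^\vee$. The remaining sheaves have codimension at least two in $\Coh_k$. For torsion of length $\ell$ the codimension is $k\ell$. For bundles with $n>0$ independent traceless endomorphisms it is greater than $n$, by \cite[Proposition 2.1.2]{BD}.

For $k=1$ the same argument works over the line bundles. It leaves one divisor $t=0$ of $\Coh_1$, whose general point is $F=F_0\oplus\C_x$. Let $S$ be the space of sections $s=(s_0,0)$ of $V_1$ at this point with $s_0(x)=0$. Its dimension is $r_1-2\ge2$, and for general $s\in S$ the zeros of $s_0$ are simple.

We claim that near such a point $(F,s)$ the operator $\De_j$ is induced by a holomorphic differential operator on the chart. Here $X_1$ is locally the product of $\Si^{d-2}$ and the stack of pairs $(A,e)$ of size two. Put $y=z_1-z_2$. The operator $\De_j$ is odd in $y$. So it is a combination of $y\,\p_y^{2m}$ and $\p_y^{2m+1}=\frac12[\p_y^2,y]\,\p_y^{2m}$, whose coefficients are operators in $z_1+z_2,z_3,\dots,z_d$ that depend holomorphically on $y^2$. These coefficients lift to the chart. By (\ref{frames}), multiplication by $y:\la\to\mu$ lifts to multiplication by $t$. The traceless part of $A$ is a vector in $\C^3$ of length $y$, and $t$ is its scalar product with a null vector that depends on $e$. The Laplacian of $\C^3$ therefore satisfies
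$$
\nabla^2(\Psi/y)=(\p_y^2\Psi)/y,\qquad \nabla^2(\Phi/t)=(\p_y^2\Phi)/t .
$$
So it lifts $\p_y^2$ on both $\mu$ and $\la$, and the claim follows.

Take an affine part $U'=B'\times\C^{r_1}$ of the chart of $V_1$ around this point, and write $t$ also for an equation of the divisor in $B'$. Represent $\De_j$ by a polynomial operator $Q\in\cD(U')[t^{-1}]$, modulo the left ideal $I$ generated by the infinitesimal action of $G$. The functions $\rho$ with $\rho Q\in\cD(U')+I$ form a homogeneous ideal of $\cO(U')$. By the claim and the faithful flatness of analytic local rings over algebraic ones, this ideal contains a homogeneous $\rho$ with $\rho(F,s)\ne0$. Hence the product $\hat\rho\,\hat Q$ of the transforms has no pole at $t=0$, modulo the action of $G$.

For general $e\in V_1^\vee$ over $F$ the map $\End F\to V_1^\vee$, $\alpha\mapsto e\circ\alpha$, is injective. So $G$ acts freely near $(F,e)$. There the symbols of operators modulo $G$ are functions on the conormal bundle to the orbits, and multiplication by $\hat\rho$ multiplies them by $\rho(F,s)$. A covector with fibre component $s$ occurs in this bundle exactly when $\langle e,\alpha s\rangle=0$ for all $\alpha\in\End F$. For $s\in S$ the only condition is $\langle e,s\rangle=0$. Since $\dim S\ge2$, general $s\in S$ occur for general $e$. Thus $\rho$ does not vanish identically on the irreducible divisor $t=0$ of the conormal bundle.

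If $\hat Q$ had a pole at $t=0$, we could subtract a holomorphic operator from it so that its principal symbol had a pole. Then $\hat\rho\,\hat Q$ would have a pole too. $\Box$

\sub{3. Proof of Theorem \ref{th1}.}
By (\ref{ord}) and (\ref{deg}), $\Theta=\iota(\De_0)$ has order zero. So it is a nonzero section of $\mu\otimes\la^{-1}=\mu^2\otimes K_\cM^{-1}$ on $\cM^\circ$. Consider the universal pair $(F,s)$. Let $\alpha,\beta,\nu\in{\rm Pic}(\cM^\circ)\otimes\mathbb Q$ be the direct images of ${\rm ch}_2(F)$, $c_1(F)^2/2$ and $c_1(F)c_1(K)$. The Grothendieck--Riemann--Roch theorem gives
$$
K_\cM=2N\alpha-2\beta,\qquad \mu_N=(N-1)\alpha-\beta+\nu/2,\qquad \det\RG(F)=\alpha-\nu/2 .
$$
The last bundle is trivialized by $s$. So a power of $\mu^2\otimes K_\cM^{-1}$ is trivial, and the same power of $\Theta$ is a regular function on $\cM^\circ$. It extends to $\cM$ and is constant. Thus $\Theta$ has no zeros. We use it to identify $\la$ with $\mu$, and call the extension of this bundle to $\cM$ the square root $K_\cM^{1/2}$. The operators $H_j=\Theta^{-1}\iota(\De_j)$ are holomorphic on $\cM^\circ$, hence on $\cM$. They commute by Section 2.1.

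It remains to compute the composition of the Legendre transformations at a general point. Let $F_k$ be the bundle of rank $k$, so that $F_{k-1}=F_k/s_k$. For $k\ge2$ a covector at $(F_k,s_k)$ is a holomorphic map $L_k:F_k\to F_{k-1}\otimes K$, and $L_N$ is induced by the Lax operator. Choose a smooth splitting $F_k=K^{k-N}\oplus F_{k-1}$. Let $e$ be the off-diagonal part of the $\bp$-operator, let $\bp+\bar A$ be the $\bp$-operator of $F_{k-1}$, and write $L_k=(s,L')$. The Legendre transformation changes the Liouville form as follows:
$$
\int_\Si\big(s\,\de e+\tr L'\de\bar A\big)\ \longmapsto\ \int_\Si\big(-e\,\de s+\tr L'\de\bar A\big).
$$
So $s_{k-1}=s=L_ks_k$. For $k>2$ we can choose a gauge with $\de s=0$, and we see that $L_{k-1}$ is induced by $L_k$. For $k=2$ put $\epsilon=\de s/s$. Then $\bp L'=se$, and $\de\bar A=-\bp\epsilon$ away from the zeros $z_i$ of $s$. So the last integral is that of $-\bp(\epsilon L')$ over the complement of the $z_i$. With the residue normalization of Serre duality it equals $\sum_iL'(z_i)\,\de z_i$. This is the map (\ref{sov}).

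The points $(z_i,p_i)$ lie on the curve (\ref{spec}). By Cramer's rule the symbols of $\De_0^{-1}\De_j$ are its coefficients in the basis given by the symbols of the $P_j$. $\Box$

\section{Absence of boundary terms}

\noindent{\bf 1. Non-injective sections.}\\
Let $U$ be the chart of $V_k$, and let $Z\subset U$ be the closed set where $s$ is not injective, that is, where $s$ takes values in the torsion $T\subset F$. Let $Z_\ell\subset Z$ be the part where $T$ has length $\ell$. It is smooth, and it is closed in the open set $U\setminus\bigcup_{m>\ell}Z_m$. At $F=F_0\oplus T$ its normal space is
$$
\Ext^1(T,F_0)\oplus\Hom(K^{k-N},F_0).
$$
This space has dimension $c=r_k+(k-1)\ell$, and the group that scales $F_0$ acts on it with weight one. Thus $Z_\ell$ is contractive, like the strata used in \cite{DG}.

The infinitesimal invariance under $G$ of a section of $\mu\otimes\bar\mu$ splits into holomorphic equations and antiholomorphic equations, which commute with each other. Below, $\Omega$ is any manifold of parameters, and {\em finite order} means one order for all compact sets.

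\begin{lem}\label{contr}
(a) A distribution on $U\times\Omega$ that is supported in $Z\times\Omega$ and satisfies the antiholomorphic invariance equations of $\bar\mu$ is zero.

(b) An invariant distribution section of $\mu\otimes\bar\mu$ of finite order on $(U\setminus Z)\times\Omega$ has a unique invariant extension to $U\times\Omega$. This extension has finite order.

(c) If a half-density on $V_k$ is locally integrable on $U\setminus Z$, then it is locally integrable on $U$.
\end{lem}
\pf We treat the strata in the order of increasing $\ell$. Near a point of $Z_\ell$ choose a holomorphic map $U\to{\rm Lie}\,G$ whose value on $Z_\ell$ is a projector of $F$ onto $F_0$ along $T$. The corresponding vector field $\xi$ vanishes on $Z_\ell$, and its linear part in the normal directions is the identity. In a frame of $\mu$ the holomorphic invariance equations imply $\cE f=0$, where $\cE=\xi-w$. By Lemma \ref{wt} the holomorphic function $w$ satisfies
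$$
w+c=\ga k(N-k)>0\qquad\mbox{on }Z_\ell .
$$
Filter the distributions supported on $Z_\ell$ by the number $m$ of holomorphic normal derivatives. On the graded pieces $\cE$ acts by $-(w+c+m)\ne0$. So $\cE$ is bijective on such distributions, and likewise $\bar\cE$. This proves (a) and the uniqueness in (b).

Let $y$ be the normal coordinates. The flow of $-\xi$ for time $n\log2$ multiplies $|y|$ by $2^{-n}$, up to a bounded factor. It carries a fixed compact set disjoint from $Z_\ell$ over the shell $|y|\asymp2^{-n}$ of a smaller neighbourhood. These maps are holomorphic and uniformly bounded, so their derivatives are uniformly bounded. The equation $\cE f=0$ transports $f$ along the flow with a holomorphic multiplier. Its product with the complex Jacobian is $O(2^{-n(w+c)})$, and so are the derivatives of this product.

Let $f$ be as in (b), of order $m$. Decompose a test function $\vf$ supported off $Z_\ell$ into pieces $\vf_n$ supported in the shells. Taylor's formula gives $\|\vf_n\|_{C^m}\le C\|\vf\|_{C^m}$, and so $|\langle f,\vf\rangle|\le C\sum_n2^{-2n(w+c)}\|\vf\|_{C^m}$. Hence $f$ has a local extension of order $m$. Correct it by a distribution supported on $Z_\ell$ so that $\cE f=0$. The order of the correction is bounded in terms of $m$. An antiholomorphic invariance operator takes $f$ to a distribution that is supported on $Z_\ell$ and killed by $\cE$, hence to zero. In particular $\bar\cE f=0$, and the same argument gives the holomorphic equations. The local extensions agree by uniqueness. This proves (b).

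For a half-density $f$, Lemma \ref{wt} shows in the same way that the integral of $|f|$ over the $n$-th shell is $O(2^{n(c+k\ell)}2^{-2nc})$. This is summable because $c>k\ell$. $\Box$

\sub{2. Two kernels.}
\vspace{-6mm}
\begin{lem}\label{L1}
Square integrable half-densities on the generic parts of $V_k$ and $V_k^\vee$ are locally integrable on the whole charts.
\end{lem}
\pf We start with $X_1$. A half-density $f(z)|dz_1\cdots dz_d|$ becomes $f/|tJ|$ on the chart. On $\tilde U$ we must integrate $|fJ/t|$. By (\ref{tri}) the successive integrals over $e_1,\dots,e_d$ in a bounded set are bounded uniformly in $A$. What remains is the integral of $|f|$, which is finite.

Lemma \ref{contr}(c) takes us from $X_k$ to $V_k$, and restriction takes us from $V_k^\vee$ to $X_{k+1}$. It remains to pass from $V_k$ to $V_k^\vee$.

By duality, the lemma says that the integral over the $G$-orbits of each non-negative test density on the chart is a square integrable half-density. Choose a Hermitian metric on $V_k$ over $B$. It suffices to consider test densities $\beta(b)\psi(|s|_b)$, since every test density is dominated by one of these. Integrate first over the scalars in $G$. Over a stable bundle $F$ we obtain, up to a constant,
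$$
\int_{b\mapsto F}\beta(b)\,|s|_b^{-r_k}.
$$
By Tonelli's theorem the square of its norm is the integral of $\beta(b)\beta(b')$ against the scalar product of $|s|_b^{-r_k}$ and $|s|_{b'}^{-r_k}$ on the projective space. The Fourier transform is unitary on homogeneous functions of this degree, and it takes $|s|_b^{-r_k}$ to $|e|_b^{-r_k}$. So the norm is the same for $V_k$ and for $V_k^\vee$. $\Box$

\medskip
Consequently each partial composition in (\ref{U}) takes values in the invariant distributions on the whole chart. By Fubini's theorem consecutive ones are related by the Fourier transform along the fibres over the whole of $B$. We extend $\cU$ to all sections on $\Si^d$ by antisymmetrization, and define $\bar\cU$ by $\bar\cU\bar\Psi=\overline{\cU\Psi}$. It takes values in $\la\otimes\bar\mu$, and up to sign it is given by the same Fourier transforms.

We need a second operator $\cW$, with values in $\mu\otimes\bar\mu$. Let $\Xi$ be a smooth section of $(|K|^{2a+2})^{\boxtimes d}$. By (\ref{frames}) its symmetrization becomes $\Xi_{\rm sym}/|J|^2$ on the chart of $X_1$. This is the direct image of a smooth density on $\tilde U$, so it is an invariant distribution. Extend it to $V_1$ by Lemma \ref{contr}(b), take the Fourier transform, restrict to $X_2$, and continue. The transforms exist and have finite order, because the distributions are homogeneous along the fibres. The result on $\cM^\circ$ is $\cW\Xi$. We carry out these steps on the Schwartz kernel, with $\Omega=\Si^d$. The operator $\cW$ commutes with complex conjugation, since all the distributions are even along the fibres.

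\sub{3. Thin sections.}
Let $\cK$ and $\cK'$ be the Schwartz kernels of $\cW$ and $\bar\cU$, stopped at any of the stacks $[U/G]$ in (\ref{chain}). Both have finite order. Take affine open sets $\Omega\subset\Si^d$ and $U'\subset U$ on which all our line bundles are trivial. Let $\cN(U')$ be the module generated by $\cK$ and $\cK'$ over the algebraic differential operators on $U'\times\Omega$. All its elements satisfy the antiholomorphic invariance equations of $\bar\mu$. Let $\La\subset T^*U$ be the closure of the conormal bundle to the $G$-orbits over the generic part. It is irreducible.

\begin{defi}
An element $m\in\cN(U')$ is {\em thin} if $Qm=0$ over a non-empty Zariski open subset of $U'$, for some $Q\in\cD(U')$ whose principal symbol does not vanish identically on $\La$.
\end{defi}

Since $m$ has finite order, we can multiply $Q$ by a function so that $Qm=0$ on all of $U'$. So $m$ is thin exactly when the characteristic variety of $\cD(U')m$ does not contain $\La$. In particular the thin elements form a $\cD(U')$-submodule. An element supported over a proper subvariety of $U'$ is thin.

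\begin{predl}\label{thin}
On each stack in (\ref{chain}) every thin element is zero.
\end{predl}
\pf The statement does not depend on the chart. Indeed, two charts are dominated by a third, which is locally the product of either of them with a general linear group $G'$. On this product $\cN$ becomes $\cN\otimes\cO(G')$. As $\cO(G')$ is a simple $\cD(G')$-module, each submodule has the form $\cN'\otimes\cO(G')$.

{\sl The stack $X_1$.} Over the divisors without multiple points, (\ref{frames}) gives $\cK'=\cK\circ J$. The elements of $\cN$ there are the kernels $\cK\circ P$, where $P$ is a rational differential operator on $\Si^d$, uniquely determined by the kernel. Operators on $S^d\Si$ act by left multiplication on $P$, and there are no zero divisors. So a thin element $m$ on the chart is supported on a hypersurface $\rho=0$, and we may assume that $t$ divides $\rho$. Then $|\rho|^{2\sigma}m=0$ for ${\rm Re}\,\sigma$ large.

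The kernel $\cK$ is the direct image of a smooth density on $\tilde U$. The kernel $\cK'$ is the direct image of a smooth density times $J/t$, which is locally integrable. A smooth density multiplied by $|\rho|^{2\sigma}\rho^{-i}/t$ continues holomorphically in $\sigma$ to a neighbourhood of the half-plane ${\rm Re}\,\sigma\ge0$. This is the existence of principal values \cite{HL}: after a resolution of singularities it reduces to the same property of $|y|^{2n\sigma}y^{-j}$ on $\C$. For a holomorphic operator $Q$ on $U'\times\Omega$ we have
$$
|\rho|^{2\sigma}Q\cK=Q\big(|\rho|^{2\sigma}\cK\big)+\sigma\sum_iQ_i(\sigma)\big(|\rho|^{2\sigma}\rho^{-i}\cK\big),
$$
with operators $Q_i$ polynomial in $\sigma$, and similarly for $\cK'$. So the continuation of $|\rho|^{2\sigma}m$ to $\sigma=0$ equals $m$. Hence $m=0$.

{\sl From $X_k$ to $V_k$.} A thin element is supported on $Z$, and it vanishes by Lemma \ref{contr}(a).

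{\sl From $V_k$ to $V_k^\vee$.} Here we use the invariance of characteristic varieties of homogeneous modules under the Fourier transform (cf.\ \cite{Br}). Over an affine open subset of $B$ the transform is a bijection between the two modules $\cN$. They are graded by the Euler operator, and so are their thin submodules. A homogeneous thin element is killed by a homogeneous $Q$ as in the definition. The symbols of $Q$ and of its transform correspond under $T^*V_k\simeq T^*V_k^\vee$. This isomorphism preserves the moment map of $G$. Over the stable bundles the zero set of the moment map is a vector bundle over the irreducible hypersurface $\langle e,s\rangle=0$, so the two varieties $\La$ correspond. Thus thin elements correspond to thin elements.

{\sl Restriction to an open set.} An element of $\cN$ on a smaller affine open set extends to the larger one after multiplication by a nonzero function. If it was thin, the extension is thin. $\Box$

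\begin{predl}\label{rel}
On $\cM^\circ$ we have $\cW\De_0=\pm\bar\cU$, and $\sum_{j=0}^dH_j\,\cW P_j(z_i)=0$ for every $i$.
\end{predl}
\pf At each step write $\De_j'$ for the transform of $\De_j$. By the Ore property there are rational operators $Q_0\ne0,Q_1,\dots,Q_d$ on $S^d\Si$ with $Q_j\De_0=Q_0\De_j$. Using (\ref{cram}), we obtain on a dense open part of $S^d\Si$ the identities
\begin{equation}\label{three}
Q_j\De_0'=Q_0\De_j',\qquad \sum_{j=0}^dQ_j\,\cK\circ P_j(z_i)=0,\qquad \cK\circ\De_0=\pm\De_0'\,\cK' .
\end{equation}
Suppose that they hold on a dense open part of $V_k$. Multiply the $Q_j$ on the left by a common denominator, so that they become polynomial along the fibres over an open set of stable bundles. Over this set the errors in the last two identities are thin elements of $\cN$. By Proposition \ref{thin} they vanish on the entire fibres. We may therefore take the Fourier transform, and (\ref{three}) holds on a dense open part of $V_k^\vee$.

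At the end of the chain $\De_0'=\Theta=1$ and $Q_j=Q_0H_j$. So $\cK\circ\De_0\mp\cK'$ vanishes on a dense open set, and $\sum_jH_j\,\cK\circ P_j(z_i)$ is killed there by $Q_0$. Both are thin on $\cM^\circ$, and so both are zero. $\Box$

\sub{4. Proofs of Theorems \ref{th2} and \ref{th3}.}
Unitarity was shown in Section 3. The complex conjugate of the first identity of Proposition \ref{rel} is $\cU=\pm\cW\bar\De_0$. The antiholomorphic operator $\bar\De_0$ commutes with all $P_j(z_i)$. So the second identity gives
\begin{equation}\label{key}
\sum_{j=0}^dH_j\,\cU P_j(z_i)=0
\end{equation}
on smooth sections. By continuity this is the first equation in (\ref{sep}), and it holds on all of $\cC_1=\cS\otimes\La^{d-1}\cH$. Apply (\ref{key}) to $M_{ik}\Phi$ and sum over $i$. By (\ref{cof}) we get the second equation in (\ref{sep}). This proves Theorem \ref{th2}.

For $\Phi=\prod_i\tau_E(z_i)$ the relations (\ref{cof}) give $\De_j\Phi=E_j\De_0\Phi$. Hence $H_jf_E=E_jf_E$. Since $f_E=\cU\Psi_E$, orthogonality and (\ref{norm}) follow from Proposition \ref{real}(a) and unitarity.

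To prove completeness, let $\Psi$ be orthogonal to all $\Psi_E$. Put $E_0=1$. By Proposition \ref{div} there is a polynomial identity
$$
\Psi=\sum_nE^n\sum_{j=0}^dE_j\,P_j\wedge Y_n,\qquad Y_n\in\cC_1,
$$
where $n$ runs over finitely many multi-indices and $P_j\wedge(u\otimes Y)=P_ju\wedge Y$. Apply $\cU$ and substitute the commuting operators $H_j$ for the variables $E_j$. We obtain, as distributions on $\cM^\circ$,
$$
\cU\Psi=\sum_nH^n\sum_{j=0}^dH_j\,\cU(P_j\wedge Y_n)=0 .
$$
Thus $\Psi=0$, and the $f_E$ form a basis.

Let $\hat H_j$ be the normal operator that multiplies $f_E$ by $E_j$. For a test half-density $\vf$ on $\cM^\circ$ we have $(H_j^*\vf,f_E)=\bar E_j(\vf,f_E)$. So $\vf$ lies in the common domain of $\hat H_j$ and $\hat H_j^*$, and $\hat H_j^*\vf=H_j^*\vf$. Pairing with another test half-density gives $\hat H_j\vf=H_j\vf$. $\Box$

\section{Conclusion}

The quantum Hitchin system on $\cM$ is a system of $d$ fermions on $\Si$. In each eigenstate they fill the $d$-dimensional cokernel of one oper with real monodromy. This cokernel is spanned by the sections $P_j\tau_E$, that is, by the variations of the oper applied to its single-valued solution. The integrals of all degrees enter in the same way.

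Three questions are not settled here. We have treated curves without marked points, and only the degree in which the map (\ref{sov}) is birational; tensoring with line bundles and dualizing gives all degrees congruent to $\pm1$ modulo $N$. We have compared our labelling of the Hamiltonians by functions on opers with that of \cite{BD} only at the level of symbols. Finally, we have worked at the critical level. The algebraic Fourier transforms remain defined when the determinant bundles are raised to complex powers, and it is natural to ask what they do to the Knizhnik--Zamolodchikov--Bernard equations and to the higher analogues proposed in \cite{LO}.

{\small
\begin{thebibliography}{EFK2}
\bibitem[AT]{AT} F.~Ambrosino, J.~Teschner, Analytic Langlands correspondence from SoV, arXiv:2510.06991.
\bibitem[BT]{BT} O.~Babelon, M.~Talon, Riemann surfaces, separation of variables and classical and quantum integrability, Phys. Lett. A 312 (2003).
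\bibitem[BD]{BD} A.~Beilinson, V.~Drinfeld, Quantization of Hitchin's integrable system and Hecke eigensheaves, preprint.
\bibitem[BK]{BK} A.~Braverman, D.~Kazhdan, Automorphic functions on moduli spaces of bundles on curves over local fields: a survey, arXiv:2112.08139.
\bibitem[Br]{Br} J.-L.~Brylinski, Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques, Ast\'erisque 140--141 (1986).
\bibitem[DDX]{DDX} P.~Dimakis, D.~Dinh, S.~Xu, Lagrangian correspondences for moduli spaces of Higgs bundles and holomorphic connections, arXiv:2604.14127.
\bibitem[DW]{DW} P.~Dimakis, R.~Wentworth, Discreteness of real ${\rm SL}_n$-opers, arXiv:2610.07453.
\bibitem[Dr]{Dr} V.~Drinfeld, Two-dimensional $l$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on ${\rm GL}(2)$, Amer. J. Math. 105 (1983).
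\bibitem[DG]{DG} V.~Drinfeld, D.~Gaitsgory, Compact generation of the category of D-modules on the stack of $G$-bundles on a curve, Cambridge J. Math. 3 (2015).
\bibitem[EFR]{EFR} B.~Enriquez, B.~Feigin, V.~Rubtsov, Separation of variables for Gaudin--Calogero systems, Compositio Math. 110 (1998).
\bibitem[ER1]{ER1} B.~Enriquez, V.~Rubtsov, Commuting families in skew fields and quantization of Beauville's fibration, Duke Math. J. 119 (2003).
\bibitem[ER2]{ER2} B.~Enriquez, V.~Rubtsov, Quantizations of the Hitchin and Beauville--Mukai integrable systems, Moscow Math. J. 5 (2005).
\bibitem[EFK1]{EFK1} P.~Etingof, E.~Frenkel, D.~Kazhdan, An analytic version of the Langlands correspondence for complex curves, arXiv:1908.09677.
\bibitem[EFK2]{EFK2} P.~Etingof, E.~Frenkel, D.~Kazhdan, Hecke operators and analytic Langlands correspondence for curves over local fields, Duke Math. J. 172 (2023).
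\bibitem[Fa]{Fa} G.~Faltings, Real projective structures on Riemann surfaces, Compositio Math. 48 (1983).
\bibitem[Fr]{Fr} E.~Frenkel, Affine algebras, Langlands duality and Bethe ansatz, arXiv:q-alg/9506003.
\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory, K.~Vilonen, On the geometric Langlands conjecture, J. Amer. Math. Soc. 15 (2002).
\bibitem[GG]{GG} W.~L.~Gan, V.~Ginzburg, Almost-commuting variety, D-modules, and Cherednik algebras, Int. Math. Res. Papers (2006).
\bibitem[GNR]{GNR} A.~Gorsky, N.~Nekrasov, V.~Rubtsov, Hilbert schemes, separated variables, and D-branes, Comm. Math. Phys. 222 (2001).
\bibitem[HL]{HL} M.~Herrera, D.~Lieberman, Residues and principal values on complex spaces, Math. Ann. 194 (1971).
\bibitem[H]{H} N.~Hitchin, Stable bundles and integrable systems, Duke Math. J. 54 (1987).
\bibitem[H\"o]{Ho} L.~H\"ormander, An introduction to complex analysis in several variables, 3rd ed., North-Holland, 1990.
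\bibitem[Hu]{Hu} J.~Hurtubise, Integrable systems and algebraic surfaces, Duke Math. J. 83 (1996).
\bibitem[La]{La} G.~Laumon, Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions, Duke Math. J. 54 (1987).
\bibitem[LO]{LO} A.~Levin, M.~Olshanetsky, Non-autonomous Hamiltonian systems related to highest Hitchin integrals, arXiv:math-ph/9904023.
\bibitem[LS]{LS} A.~Leznov, M.~Saveliev, Group-theoretical methods for integration of nonlinear dynamical systems, Birkh\"auser, 1992.
\bibitem[Sk]{Sk} E.~Sklyanin, Separation of variables: new trends, Progr. Theoret. Phys. Suppl. 118 (1995).
\bibitem[SW]{SW} E.~Stein, G.~Weiss, Introduction to Fourier analysis on Euclidean spaces, Princeton Univ. Press, 1971.
\bibitem[T]{T} J.~Teschner, Quantisation conditions of the quantum Hitchin system and the real geometric Langlands correspondence, arXiv:1707.07873.
\end{thebibliography}
}

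\end{document}
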